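# Aspherical conformally flat manifolds with prescribed retracts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a conformally flat version of Davis's reflection group trick: every compact aspherical parallelizable $n$-manifold with non-empty boundary is a retract of a closed aspherical conformally flat $n$-manifold. For a domain in $\mathbf R^n$, the closed manifold can be uniformized by a convex cocompact Kleinian group. It follows that in each dimension $n\ge4$ there are closed aspherical conformally flat manifolds which are not covered by $\mathbf R^n$. It also follows that every group with a finite classifying space is a retract of the fundamental group of a closed aspherical conformally flat manifold.

## 1. Introduction: results and examples

**1.1. Conformally flat and Kleinian manifolds.** Let $n\ge3$. An $n$-manifold is *conformally flat* if it carries a metric which is locally conformal to the Euclidean metric $g_E$. Equivalently, it has an atlas with values in $S^n$ and with transition maps in $\mathrm{M\ddot ob}(S^n)=\mathrm{Isom}(\mathbf H^{n+1})$.

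Let $\Gamma\subset\mathrm{M\ddot ob}(S^n)$ be discrete and torsion-free, and let $\Omega$ be an invariant component of its domain of discontinuity $\Omega(\Gamma)$. Then $\Omega/\Gamma$ is conformally flat, and we call it a *Kleinian manifold*. The group $\Gamma$ is *convex cocompact* if it is finitely generated and its orbit maps into $\mathbf H^{n+1}$ are quasi-isometric embeddings. See [19] for a survey.

The standard closed aspherical conformally flat manifolds are the quotients of $\mathbf R^n$, $\mathbf H^n$ and $\mathbf H^{n-1}\times\mathbf R$, and the examples of Gromov–Thurston [15] and Gromov–Lawson–Thurston [14]. All of them are covered by $\mathbf R^n$.

**1.2. The reflection group trick.** Davis [5] showed that for $n\ge4$ a closed aspherical $n$-manifold need not be covered by $\mathbf R^n$. His method makes any compact aspherical manifold with triangulated boundary a retract of a closed aspherical manifold, and it is the main source of exotic examples in the subject [6, Chapter 11]. We consider the following problem.

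*Is every closed aspherical conformally flat manifold covered by Euclidean space? More generally, does the conclusion of the reflection group trick hold among conformally flat manifolds?*

Davis's construction does not apply directly. Its mirrors would have to lie on round spheres and meet at prescribed angles, which in general gives more equations than unknowns. To our knowledge both questions have been open in every dimension $n\ge4$.

**1.3. General results.** A compact connected $n$-manifold with non-empty boundary immerses in $\mathbf R^n$ if and only if it is parallelizable [17].

**Theorem A.** *Let $Z$ be a compact connected aspherical smooth manifold with non-empty boundary, $\dim Z=n\ge3$, and let $\iota:Z\to\mathbf R^n$ be an immersion. Then there are a closed aspherical conformally flat $n$-manifold $M$ and a conformal embedding $(Z,\iota^*g_E)\to M$ whose image is a retract of $M$.*

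**Remark 1.1.** Some tangential hypothesis is necessary, because conformally flat manifolds have trivial real Pontryagin classes. For example, the product of a closed complex hyperbolic surface with $[0,1]$ embeds in no conformally flat $5$-manifold. We do not know whether Theorem A extends to flat conformal structures on $Z$ with arbitrary holonomy.

For embedded $Z$ we obtain more.

**Theorem A′.** *Let $Z\subset\mathbf R^n$ be a compact connected aspherical smooth domain, $n\ge3$, and let $U$ be a neighborhood of $Z$. Then there are a torsion-free convex cocompact group $\Gamma\subset\mathrm{M\ddot ob}(S^n)$ and an invariant component $\Omega$ of $\Omega(\Gamma)$ such that:*

1. *$Z\subset\Omega\subset U$;*
2. *$M=\Omega/\Gamma$ is closed and aspherical, and the projection embeds $Z$ as a retract of $M$;*
3. *if $Z$ is contractible, then so is $\Omega$.*

The proof has two steps. First we turn the cone over $Z$ into a compact hyperbolic polyhedron. Its angles are those of the cone, and its local conical structure persists on balls of arbitrarily large radius. Then we show that, far from the boundary of this polyhedron, the distance to the boundary is almost a Busemann function. A smoothed level set is therefore locally convex, and its Gauss map gives the flat conformal structure.

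**1.4. Results on universal covers and fundamental groups.** A one-ended manifold is *simply connected at infinity* if every compact set $C$ lies in a compact set $C'$ such that all loops outside $C'$ contract outside $C$. This holds for $\mathbf R^n$, $n\ge3$.

**Theorem B.** *For every $n\ge4$ there is a torsion-free convex cocompact group $\Gamma\subset\mathrm{M\ddot ob}(S^n)$ such that $\Omega(\Gamma)$ has an invariant component $\Omega$ which is contractible and is not simply connected at infinity. Thus $\Omega/\Gamma$ is a closed aspherical conformally flat manifold whose universal cover is not homeomorphic to $\mathbf R^n$.*

The range of dimensions is optimal, since closed aspherical $3$-manifolds are covered by $\mathbf R^3$ by geometrization.

**Theorem C.** *Let $G$ be a group with a finite $k$-dimensional classifying space, and let $n\ge\max\{2k,3\}$. Then $G$ is a retract of the fundamental group of a closed aspherical Kleinian $n$-manifold.*

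**1.5. Examples. 1.** Let $G$ be the free product of the following groups, each of which has a finite $2$-dimensional classifying space:

- the Baumslag–Solitar group $BS(2,3)$;
- a group with a finite aspherical presentation and unsolvable word problem [3];
- a torsion-free cocompact lattice in $SL_3(\mathbf Q_p)$.

For each $n\ge4$, Theorem C gives a closed aspherical Kleinian $n$-manifold whose fundamental group is not residually finite, has unsolvable word problem, and contains an infinite group with property (T).

**Example 2.** Let $Y$ be a closed aspherical stably parallelizable $(n-1)$-manifold. By Theorem A for $Z=Y\times[0,1]$, it is a two-sided hypersurface and a retract in a closed aspherical conformally flat $n$-manifold. This applies to every closed orientable aspherical $3$-manifold, including the Nil and Sol manifolds, which are not conformally flat themselves [13].

**Remark 1.2.** Rational injectivity of the assembly map passes to retracts. So, as in [6, Chapter 11], the Novikov conjecture for fundamental groups of closed aspherical Kleinian manifolds implies it for all groups with a finite classifying space.

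**1.6. Earlier work.** Kapovich [18] used reflection groups in $S^4$ to show that every closed spin $4$-manifold is a connected summand of a conformally flat one. That theorem does not address asphericity. Davis and Januszkiewicz [7] found closed aspherical manifolds with word-hyperbolic fundamental group which are not covered by $\mathbf R^n$. Their metrics are singular and give no flat conformal structure.

The closest result to Theorem B is due to Douba, Lee, Marquis and Ruffoni [9]. They construct convex cocompact groups whose limit set is a Čech cohomology $3$-sphere other than $S^3$. These limit sets have large codimension, and by Alexander duality their complements are not contractible.

Section 3 is an oblique version of the strict hyperbolization of Charney and Davis [2], who cut an arithmetic manifold along orthogonal hypersurfaces. The congruence argument goes back to Millson [23], and the intersections of our hypersurfaces are special cycles as in [20]. The covering argument in Proposition 4.2 follows the relative hyperbolization of Davis, Januszkiewicz and Weinberger [8]. For the hyperbolic Gauss map see [11].

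**1.7. Outline.** Section 2 derives Theorems B and C from Theorem A′. Section 3 hyperbolizes complexes of lattice parallelepipeds. Section 4 contains the proofs of Theorems A and A′.

## 2. Proofs of Theorems B and C

**2.1. Proof of Theorem B.** Choose a compact contractible smooth domain $Z\subset\mathbf R^n$ whose boundary $Y$ is not simply connected. For $n=4$ we take Mazur's manifold, whose double is $S^4$ [21]. For $n\ge5$ we take, following Newman [24], the complement in $S^n$ of a regular neighborhood of an acyclic $2$-complex with non-trivial fundamental group.

Let $U=Z\cup(Y\times[0,1))$ be the union of $Z$ with an exterior collar. Theorem A′ gives a contractible $\Omega$ with $Z\subset\Omega\subset U$.

Suppose that $\Omega$ is simply connected at infinity. Then there is a compact smooth domain $Z'\subset\Omega$, with $Z\subset\operatorname{int}Z'$, such that every loop in $\partial Z'$ contracts in $\Omega\setminus Z\subset Y\times(0,1)$. Hence the projection $\partial Z'\to Y$ lifts to the universal cover of $Y$. Its degree is therefore zero or a multiple of $|\pi_1(Y)|>1$.

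On the other hand, $Z'\setminus\operatorname{int}Z$ is an oriented cobordism in $Y\times[0,1)$ between $Y\times\{0\}$ and $\partial Z'$. So the degree is one, a contradiction. $\Box$

**2.2. Proof of Theorem C.** By a theorem of Stallings (see [10]), a finite $k$-dimensional complex is homotopy equivalent to a compact polyhedron in $\mathbf R^{2k}$. Apply this to the classifying space of $G$, and let $Z$ be a smooth regular neighborhood of the resulting polyhedron in $\mathbf R^n$. Then $Z$ is aspherical and $\pi_1(Z)=G$, so Theorem A′ applies. $\Box$

## 3. Parallelepipeds

**3.1. The result.** Put $N=n+1$ and $H=\mathbf H^N$. We fix $o\in H$ and identify $T_oH$ with $\mathbf R^N$. We identify the unit sphere $S^n\subset T_oH$ with the ideal boundary of $H$.

**Definition 3.1.** A *frame* is a subset $\sigma$, possibly empty, of a basis of $\mathbf Z^N$. It spans the parallelepiped
$$\Pi_\sigma=\Big\{\sum_{u\in\sigma}t_uu\ \Big|\ 0\le t_u\le1\Big\}.$$
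A face of $\Pi_\sigma$ is given by a subset $\tau\subset\sigma$ together with values $t_u\in\{0,1\}$ for $u\in\sigma\setminus\tau$. We identify it with $\Pi_\tau$ by translation.

Let $\mathcal S$ be a finite set of frames, closed under taking subsets. An *$\mathcal S$-complex* is a regular cell complex in which each closed cell $e$ is identified with some $\Pi_{\sigma(e)}$, $\sigma(e)\in\mathcal S$, compatibly with these identifications of faces. It is *embedded* if it has an embedding in $\mathbf R^N$ which is a translation on each cell.

Let $f$ be a cell of a finite $\mathcal S$-complex $J$. For a cell $e\supset f$, let $T_fe\subset\mathbf R^N$ be the tangent cone of $e$ at an interior point of $f$. The unit vectors of these cones, glued as in $J$, form a piecewise spherical polyhedron $\ell_f$. It has a natural map to $S^n$, which is injective if $J$ is embedded.

For $\ell=\ell_f$, let $C(\ell)$ be the cone over $\ell$ with the metric $dr^2+\sinh^2r\,g_\ell$. It maps to $H$ by $(r,\theta)\mapsto\exp_o(r\theta)$. The distance $d$ between $(r,\theta)$ and $(r',\theta')$ in $C(\ell)$ is given by
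$$\sinh^2\frac d2=\sinh^2\frac{r-r'}2+\sinh r\,\sinh r'\,\sin^2\frac\alpha2,\qquad\alpha=\min\{\pi,\operatorname{dist}_\ell(\theta,\theta')\},\tag{1}$$
and balls about the apex are convex [1, I.5].

We shall construct non-empty compact hyperbolic manifolds with corners $Q_\sigma$, of dimension $|\sigma|$ and not necessarily connected. The boundary of $Q_\sigma$ is assembled from copies of the $Q_\tau$ exactly as that of $\Pi_\sigma$ is assembled from copies of the $\Pi_\tau$.

Replacing each cell $e$ of an $\mathcal S$-complex $J$ by $Q_{\sigma(e)}$ gives a piecewise hyperbolic space $\mathcal H(J)$. We call the interior of the piece which replaces $e$ the *stratum over $e$*.

**Theorem 3.1.** *Fix $\mathcal S$. For every sufficiently large $L$ there are such pieces $Q_\sigma$, a closed hyperbolic $N$-manifold $X$, and length-preserving maps $\Phi:\mathcal H(J)\to X$, compatible with passing to subcomplexes, with the following properties.*

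**(i)** *Let $J$ be finite and $y\in\mathcal H(J)$. Then there are a point $p$, in the stratum over some cell $f$, and a radius $\rho\ge\operatorname{dist}(y,p)+L$, such that $B(p,\rho)$ is a copy of the $\rho$-ball about the apex of $C(\ell_f)$. This identification preserves lengths and strata. On $B(p,\rho)$, a lift of $\Phi$ is the natural map $C(\ell_f)\to H$ followed by an isometry.*

**(ii)** *Let $J$ be finite and embedded. There are constants $L_J,\lambda,c$, depending only on $J$, such that the following holds if $L\ge L_J$. For each component $P$ of $\mathcal H(J)$, the lift $\tilde\Phi:\tilde P\to H$ to the universal cover is injective, and*
$$\operatorname{dist}(y,y')\le\lambda\operatorname{dist}(\tilde\Phi y,\tilde\Phi y')+c.$$
*Moreover, the image of any shortest path lies within distance $c$ of the segment joining its ends. In particular, $\Phi$ maps $\pi_1(P)$ isomorphically onto a convex cocompact group.*

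**(iii)** *For every $J$, finite or not, the components of $\mathcal H(J)$ are aspherical.*

We use two standard results.

**Fact 3.1** ([4, Chapter 3]). *For each $\lambda_0\ge1$ there are $L_0,\lambda,c$ with the following property. Let $\gamma$ be a unit speed path in $H$ such that $|s-t|\le\lambda_0\operatorname{dist}(\gamma(s),\gamma(t))$ whenever $|s-t|<L_0$. Then $|s-t|\le\lambda\operatorname{dist}(\gamma(s),\gamma(t))+c$ for all $s,t$, and $\gamma$ lies within distance $c$ of the segment joining its ends.*

**Fact 3.2** (Whitehead; see [16, Theorem 1B.11]). *Let a CW complex be the union of subcomplexes $P_1$ and $P_2$. Suppose that the components of $P_1$, $P_2$ and $P_1\cap P_2$ are aspherical, and that both inclusions of $P_1\cap P_2$ are $\pi_1$-injective on each component. Then the components of $P_1\cup P_2$ are aspherical, and the inclusions of $P_1$ and $P_2$ are $\pi_1$-injective on each component.*

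**3.2. Walls.** For each $\sigma\in\mathcal S$, choose a basis of $\mathbf Z^N$ containing $\sigma$, and take the dual basis for the Euclidean product. Let $a_{\sigma,u}$ be the vector dual to $u\in\sigma$. The remaining dual vectors form a basis $A_\sigma$ of $\sigma^\perp\cap\mathbf Z^N$. Let $A$ be the finite set of all vectors in these dual bases.

Put $\mathcal O=\mathbf Z[\sqrt2]$ and
$$\langle x,y\rangle=-\sqrt2\,x_0y_0+x_1y_1+\dots+x_Ny_N.$$
The Galois conjugate of this form is positive definite. We take $H=\{\langle x,x\rangle=-1,\ x_0>0\}$ with $o$ on the $x_0$-axis, so that $\mathbf R^N=\{x_0=0\}$.

The orientation-preserving isometries with entries in $\mathcal O$ form a cocompact lattice $\Delta$. Let $\Delta(m)$ be its principal congruence subgroup of level $m\in\mathbf N$, and put $X=H/\Delta(m)$.

A *wall of type* $a\in A$ is a vector $b\in\mathcal O^{N+1}$ with
$$b\equiv a\pmod m,\qquad\langle b,b\rangle=\langle a,a\rangle.$$
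We regard it as the hyperplane $b^\perp\subset H$, cooriented by $b$. The group $\Delta(m)$ permutes the walls of each type. The walls form a locally finite family, since those meeting a compact set are bounded together with their Galois conjugates.

**Lemma 3.2.** *Let $\rho>0$. For all large $m$, the space $X$ is a manifold of injectivity radius greater than $\rho$, and the following holds. If walls $b_1,\dots,b_s$ of types $a_1,\dots,a_s$ meet one ball of radius $\rho$, then an isometry of $H$ takes each $a_i$ to $b_i$.*

*Proof.* The elements of $\Delta$ which move some point by at most $2\rho$ form finitely many conjugacy classes. For large $m$, the normal subgroup $\Delta(m)$ avoids the non-trivial ones. This gives the first assertion.

Next, $|\langle b_i,b_j\rangle|\le|a_i||a_j|\cosh2\rho$. By the Cauchy–Schwarz inequality, the conjugate of $\langle b_i,b_j\rangle$ has absolute value at most $|a_i||a_j|$. Thus $\langle b_i,b_j\rangle-\langle a_i,a_j\rangle$ is an element of $m\mathcal O$ whose norm is bounded independently of $m$. It vanishes for large $m$.

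If $\sum c_ia_i=0$ with $c_i\in\mathbf Q$, then $\sum c_ib_i$ is a null vector. It is zero because the conjugate form is definite. Hence $a_i\mapsto b_i$ defines a linear isometry between positive definite subspaces, and this extends to an isometry of $H$. $\Box$

In particular, a ball of radius $\rho$ meets at most one wall of each type. So the walls of type $a$ project to a closed, embedded, cooriented, totally geodesic hypersurface $W(a)\subset X$, which contains the image of $o$. Lemma 3.2 also gives the following closure property.

**(∗)** *If $x$ lies on walls $b_i$ of types $a_i$, and $a=\sum c_ia_i\in A$ with $c_i\in\mathbf Z$, then $\sum c_ib_i$ is a wall of type $a$ through $x$.*

**Lemma 3.3.** *Let $L>0$. For all large $m$ and every $x\in H$, there is a ball $B(q,\rho)$ with $\rho\ge\operatorname{dist}(x,q)+L$ such that every wall meeting this ball contains $q$. The conclusions of Lemma 3.2 hold for this radius $\rho$.*

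*Proof.* For a subspace $E\subset\mathbf R^N$, the number $\sinh\operatorname{dist}(x,E^\perp)$ is the length of the projection of $x$ to $E$. Hence there is $c_0\ge1$, depending only on $A$, with this property: a point within distance $\rho$ of several hyperplanes $a^\perp$, $a\in A$, is within distance $c_0\rho$ of their intersection. Put $\rho_i=(1+c_0)^iL$, and choose $m$ by Lemma 3.2 for the radius $\rho_{|A|}$.

Start with $q_0=x$. If every wall meeting $B_i=B(q_i,\rho_i)$ contains $q_i$, we stop. Otherwise, by Lemma 3.2, these walls have a common point $q_{i+1}$ within distance $c_0\rho_i$ of $q_i$. Then $B_i\subset B_{i+1}$ and $\operatorname{dist}(x,q_{i+1})+L\le\rho_{i+1}$.

If we do not stop at $B_{i+1}$, it meets a wall which misses $B_i$. So if we do not stop at $B_i$, it meets at least $i+1$ walls. As there are only $|A|$ types, we stop at some $i\le|A|$. $\Box$

**3.3. The pieces.** Given $L$, fix $m$ as in Lemma 3.3, and put
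$$X_\sigma=\bigcap_{a\in A_\sigma}W(a).$$
This is a non-empty closed totally geodesic submanifold of dimension $|\sigma|$. It equals $X$ if $\sigma$ is a basis. By (∗), any other basis of $\sigma^\perp\cap\mathbf Z^N$ contained in $A$ gives the same intersection. Therefore
$$X_\tau=X_\sigma\cap\bigcap_{u\in\sigma\setminus\tau}W(a_{\sigma,u})\qquad\text{for }\tau\subset\sigma.\tag{2}$$

The hypersurfaces $X_{\sigma\setminus\{u\}}\subset X_\sigma$, $u\in\sigma$, have linearly independent normals wherever they meet. We coorient them by the walls of type $a_{\sigma,u}$. For $u\in\tau\subset\sigma$ we have $a_{\sigma,u}-a_{\tau,u}\in\tau^\perp\cap\mathbf Z^N$. So, by (∗), these two types induce the same coorientation of $X_{\tau\setminus\{u\}}$ in $X_\tau$.

Let $Q_\sigma$ be $X_\sigma$ cut open along all the $X_{\sigma\setminus\{u\}}$. A point of $Q_\sigma$ is a point $x\in X_\sigma$ together with a side of each of these hypersurfaces through $x$. We label the positive side of $X_{\sigma\setminus\{u\}}$ by $t_u=0$ and the negative side by $t_u=1$. This agrees with $\Pi_\sigma$, on which $t_u=\langle a_{\sigma,u},\cdot\rangle$.

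A face of $\Pi_\sigma$ prescribes $t_u$ for $u\in\sigma\setminus\tau$. By (2), it thus defines an embedding $Q_\tau\to Q_\sigma$. These embeddings compose like the inclusions of faces, and they commute with the natural maps to $X$. This defines $\mathcal H(J)$ and $\Phi$.

**Proof of Theorem 3.1. (i)** Let $B=B(q,\rho)\subset X$ be the embedded ball which Lemma 3.3 gives for the point $\Phi(y)$. By Lemma 3.2 we can identify $B$ with $B(o,\rho)\subset H$ so that each wall of type $a$ meeting $B$ becomes the vector $a$.

For each cell $e$, the preimage of $B$ in $Q_{\sigma(e)}$ is then a disjoint union of sectors, each with its apex over $q$. If the apex lies in the stratum over $f\subset e$, the sector is $B\cap\exp_o(T_fe)$. The gluing maps carry sectors into sectors with the same apex.

Hence the component of $\Phi^{-1}(B)$ containing $y$ consists of the sectors at a single point $p$, one for each cell $e\supset f$. This is the $\rho$-ball in $C(\ell_f)$. Since $\Phi$ preserves lengths, it equals $B(p,\rho)$, and $\operatorname{dist}(y,p)=\operatorname{dist}(\Phi(y),q)$.

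**(ii)** The finitely many $\ell_f$ are compact polyhedra in $S^n$. So there is $\lambda_0\ge1$, depending only on $J$, such that the number $\alpha$ in (1) is at most $\lambda_0$ times the spherical distance between $\theta$ and $\theta'$. Let $d$ and $d_H$ be the distances between two points in $C(\ell_f)$ and between their images in $H$. Formula (1) gives
$$\sinh(d/2)\le\lambda_0\sinh(d_H/2)\le\sinh(\lambda_0d_H/2),$$
that is, $d\le\lambda_0d_H$.

The balls in (i) are contractible and therefore lift to $\tilde P$. Thus
$$\operatorname{dist}(y,y')\le\lambda_0\operatorname{dist}(\tilde\Phi y,\tilde\Phi y')\quad\text{whenever }\operatorname{dist}(y,y')<L.\tag{3}$$
Take $L_0,\lambda,c$ from Fact 3.1 and let $L_J>\max\{L_0,c\}$. Applying Fact 3.1 to the images of shortest paths gives both estimates. If $\tilde\Phi y=\tilde\Phi y'$, then $\operatorname{dist}(y,y')\le c<L$, and $y=y'$ by (3). The last assertion follows by equivariance, since $P$ is compact.

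**(iii)** Let $L\ge L_{\partial\Pi_\sigma}$ for all non-empty $\sigma\in\mathcal S$. By (ii), the map $\partial Q_\sigma=\mathcal H(\partial\Pi_\sigma)\to X$ is $\pi_1$-injective on each component. Hence so is $\partial Q_\sigma\to Q_\sigma$. The components of $Q_\sigma$ are compact and locally convex, and are therefore aspherical.

For finite $J$ we prove two statements by induction on the number of cells:

- the components of $\mathcal H(J)$ are aspherical;
- for each subcomplex $J'$, the inclusion $\mathcal H(J')\to\mathcal H(J)$ is $\pi_1$-injective on each component.

Given $J'\ne J$, choose a maximal cell $e$ of $J$ which is not in $J'$. Let $J_1$ be $J$ without the interior of $e$. Then
$$\mathcal H(J)=\mathcal H(J_1)\cup_{\mathcal H(\partial e)}Q_{\sigma(e)}.$$
By the induction hypothesis and the preceding paragraph, Fact 3.2 applies. It gives both statements for $J$, since $J'\subset J_1$.

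For infinite $J$ we use the weak topology. The image of any sphere lies over a finite subcomplex, and the assertion follows. $\Box$

## 4. Proofs of Theorems A and A′

**4.1. The cone over $Z$.** After a Möbius transformation, we regard $\iota$ as an immersion into the hemisphere $S^n\cap\{x_N>0\}$. Attach an open collar to $Z$, and extend $\iota$ to an immersion of the resulting manifold $Z^+$. In the setting of Theorem A′ we take $Z^+\subset U$, with $\iota$ the inclusion.

**Lemma 4.1.** *There is a compact triangulated PL $n$-manifold $T\subset Z^+$, with $Z\subset\operatorname{int}T$, such that the inclusion $Z\to T$ is a homotopy equivalence and $\iota$ maps each simplex homeomorphically onto the set of unit vectors of the cone spanned by a frame.*

*Proof.* Identify the hemisphere with $\{x_N=1\}$ by central projection. Triangulate smoothly the union of $Z$ with a closed subcollar. After subdivision, $\iota$ is $C^1$-approximated on each simplex by a simplexwise affine map $\iota'$ with rational vertices [22, §9]. Then $\iota'=\iota\circ h$, where $h$ approximates the inclusion in the same sense and is therefore an embedding [22, §8]. Let $T$ be the image of $h$.

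The simplices of $T$ span rational simplicial cones. Finitely many stellar subdivisions make the primitive generators of each cone part of a lattice basis [12, §2.6]. Each subdivision involves only the star of one simplex, so this procedure does not require $\iota$ to be injective. $\Box$

Let $\mathcal S$ consist of these frames and the empty frame. Take one parallelepiped for each simplex of $T$, and glue them along their faces through $0$ as the simplices are glued. This gives an $\mathcal S$-complex $K$, which is a cone over $T$ with apex $0$. If $\iota$ is injective, $K$ is embedded.

The space $K\setminus\{0\}\cong T\times(0,1]$ is a manifold with boundary, immersed in $\mathbf R^N$. Let $\partial K$ be the subcomplex consisting of this boundary and $0$.

Let $D$ be a large number, depending only on the data chosen so far. Apply Theorem 3.1 with $L=5D$, and put
$$R=\mathcal H(K),\qquad\partial R=\mathcal H(\partial K),\qquad R^\circ=R\setminus\partial R,\qquad V=\mathcal H(\{0\}).$$
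By Theorem 3.1(i), $R\setminus V$ is a manifold with boundary, and $\Phi$ is a local isometry on its interior $R^\circ$. The set $V$ is finite and non-empty.

In a cone, only the apex can lie in a zero-dimensional stratum. So for $v\in V$, the ball $B(v,L)$ is the $L$-ball about the apex of $C(T)$. Let $T_v\cong T$ be the sphere of radius $1$ about $v$.

Removing the open balls $B(v,1)$ from $R$ leaves a compact topological manifold $R^*$. Its boundary $M_0$ is obtained from $\partial R$ by replacing the cone over $\partial T$ at each $v$ with $T_v$.

**Proposition 4.2.** *The components of $M_0$ are aspherical.*

*Proof.* Let $\hat T$ be the universal cover of $T$. It is contractible. Construct $\hat K$, $\partial\hat K$ and $\hat M_0$ from $\hat T$ in the same way, using the same frames and the same pieces. The group $\pi_1(T)$ freely permutes the cells of $\hat K$ other than $0$. Hence $\hat M_0\to M_0$ is a covering.

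The space $\hat M_0$ is obtained from $\mathcal H(\partial\hat K)$ by replacing finitely many disjoint cones over $\partial\hat T$ with copies of $\hat T$. Collapsing each of these contractible subcomplexes to a point gives the same quotient in both cases. Thus $\hat M_0\simeq\mathcal H(\partial\hat K)$, and Theorem 3.1(iii) applies. $\Box$

**4.2. A convex hypersurface.** Let $\delta=\operatorname{dist}(\cdot,\partial R)$. Fix a smooth non-negative radial kernel on $H$, of integral one and with support in the open unit ball. Let $F$ be the average of $\delta$ against this kernel. Then $F$ is smooth on $\{1<\delta<\infty\}$, and $|F-\delta|\le1$. Put
$$\Sigma=\{F=D\}\subset\{|\delta-D|\le1\}.$$

Let $0<\delta(y)<D+2$. A *chart at $y$* is a conical ball $B(p,\rho)$ as in Theorem 3.1(i), subject only to $\rho\ge\operatorname{dist}(y,p)+3D$. Such a ball meets $\partial R$. So $p\in\partial R$, and within the ball $\partial R$ is the cone over the boundary $\partial\ell$ of $\ell=\ell_f$.

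Let $(r,\theta)$ be polar coordinates in the chart, and put $\beta=\min\{\pi/2,\operatorname{dist}_\ell(\theta,\partial\ell)\}$. Paths of length at most $D+4$ starting in $B(y,2)$ stay in the chart. Thus on $B(y,2)$ we may compute $\delta$ in $C(\ell)$, and (1) gives
$$\sinh\delta=\sinh r\,\sin\beta.\tag{4}$$

**Proposition 4.3.** *For large $D$ the following holds.*

**(a)** *If $|\delta(y)-D|\le1$, then at $y$, in every chart at $y$,*
$$\nabla F=\partial_r+O(e^{-D}),\qquad\nabla^2F=g-dr^2+O(e^{-D}).$$
*Here $g$ is the hyperbolic metric, and the constants depend only on $n$ and the kernel. In particular, $\Sigma$ is a closed smooth hypersurface whose principal curvatures, with $\nabla F$ as outer normal, are $1+O(e^{-D})$.*

**(b)** *There is a homotopy equivalence $\Sigma\to M_0$ which is homotopic in $R$ to the inclusion.*

*Proof.* **(a)** The ball $B(y,2)$ lies in $R^\circ$, and the chart maps it isometrically onto a ball of $H$. On it we have $r\ge\delta\ge D-3$. For $z\in B(y,2)$, the form of the cone metric gives
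$$|\beta(z)-\beta(y)|\le\frac2{\sinh(r(y)-2)}.$$
Together with (4), this implies
$$\left|\frac{\sin\beta(z)}{\sin\beta(y)}-1\right|\le\frac{2\sinh r(y)}{\sinh(r(y)-2)\,\sinh\delta(y)}=O(e^{-D}).$$
Taking logarithms in (4), we obtain $\delta=r+\mathrm{const}+O(e^{-D})$ on $B(y,2)$.

The function $r$ is the distance in $H$ from the image of $p$. Let $t=\operatorname{dist}(y,z)$, and let $\varphi$ be the angle at $y$ between the directions to $z$ and to $p$. The law of cosines gives
$$r(z)=r(y)+\eta(z)+O(e^{-D}),\qquad\eta(z)=\log(\cosh t-\sinh t\cos\varphi).$$
Here $\eta$ is a Busemann function, with $\nabla\eta(y)=\partial_r$ and $\nabla^2\eta=g-d\eta^2$.

The isometries fixing the ideal point of $\eta$ act transitively on $H$ and change $\eta$ by constants. Therefore the average of $\eta$ against a radial kernel is $\eta+\mathrm{const}$. Differentiating the kernel, we conclude that $F-\eta-\mathrm{const}$ is $O(e^{-D})$ in $C^2(B(y,1))$. This proves (a).

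**(b)** Since $L=5D$, the ball which Theorem 3.1(i) assigns to a point is also a chart at all nearby points. A partition of unity thus gives a smooth vector field $\xi$ on $\{0<\delta<D+2\}$ which, at each point, is a convex combination of the fields $\partial_r$ of charts at that point.

By (a), $\xi F>0$ where $|\delta-D|\le1$. By (4), $\partial_r\log\sinh\delta=\coth r\ge1$. So $\xi(\log\sinh\delta)\ge1$ wherever the Lipschitz function $\delta$ is differentiable. By Fubini's theorem in flow boxes and continuity, $\log\sinh\delta$ increases at rate at least one along every trajectory.

It follows that each trajectory through $\{0<\delta<D-1\}$ crosses $\Sigma$ exactly once, and that $\delta\to0$ along each backward trajectory. Multiply $\xi$ by a positive function to make it complete. Its flow then embeds $\Sigma\times(-\infty,0]$ in $R^\circ$. The complements of the sets $\Sigma\times(-\infty,-t)$ are compact and exhaust $R^\circ$.

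On the other hand, the maps $r\mapsto1+r/2$ on the balls $B(v,2)$, extended by the identity, give a homeomorphism $R^\circ\to\operatorname{int}R^*$. It is homotopic in $R$ to the inclusion. A collar of $M_0$ in $R^*$ therefore gives a second family of sets $M_0\times(0,s)\subset R^\circ$ whose complements are compact and exhaust $R^\circ$.

Choose $E_1\subset E_2\subset E_3\subset E_4$ alternately from the two families, with $E_2$ in the first. The inclusions $E_1\subset E_3$ and $E_2\subset E_4$ are homotopy equivalences, and hence so is $E_2\subset E_3$. This proves (b). $\Box$

Lift a small part of $\Sigma$ to $H$ by means of $\Phi$, and send each point to the end of its outer normal ray. The differential of this *Gauss map* $\nu$ is, up to a similarity, the identity plus the shape operator. By (a), $\nu$ is a local diffeomorphism. Different lifts differ by elements of $\Delta(m)$. Hence these maps form a flat conformal structure on $\Sigma$.

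**4.3. Proof of Theorem A.** Fix $v\in V$. After conjugating the lattice by an isometry, we may assume that on $B(v,L)$ a lift of $\Phi$ is
$$(r,\theta)\mapsto\exp_o(r\,\iota(\theta)).\tag{5}$$

Let $Z_1\subset\operatorname{int}T$ be the union of $Z$ with a small closed collar, chosen independently of $D$. The function $\beta$ has a positive lower bound on $Z_1$. So for large $D$ and $\theta\in Z_1$, the function $\delta$ increases along the ray from $v$ in the direction $\theta$ and reaches $D+1$ before $r=2D$, by (4). Along this segment $B(v,L)$ is a chart. By Proposition 4.3(a), the segment crosses $\Sigma$ exactly once, and does so transversally.

This defines a smooth embedding $j_1:Z_1\to\Sigma$. Let $M$ be the component of $\Sigma$ containing its image. Then $M$ is closed and conformally flat. It is aspherical by Propositions 4.2 and 4.3(b).

Next we make the embedding conformal. The point $j_1(\theta)$ has $r\ge D-1$, and the outer normal there makes an acute angle with $\partial_r$. So in the lift (5), the point $\nu(j_1(\theta))$ is within $O(e^{-D})$ of $\iota(\theta)$. Hence $\nu\circ j_1=\iota\circ h$, where $h:Z_1\to Z^+$ is a local diffeomorphism uniformly close to the inclusion.

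The map $h$ has degree one over each point of $Z$, and its Jacobian has constant sign since $Z_1$ is connected. Thus each point of $Z$ has exactly one preimage. The map $j=j_1\circ h^{-1}:Z\to M$ is an embedding, homotopic to $j_1|_Z$, and it satisfies
$$\nu\circ j=\iota.\tag{6}$$
In particular, $j$ is conformal.

It remains to find the retraction. There is a map $\kappa:R\to K$ which takes each stratum into the corresponding open cell. Indeed, the cells are convex, so $\kappa$ can be constructed by induction on their dimension. Consider the composite
$$\mu:R\setminus V\xrightarrow{\ \kappa\ }K\setminus\{0\}\longrightarrow T.$$
On $T_v\cong T$ it takes each simplex into itself, and so it is homotopic to the identity there.

The map $j$ is homotopic in $R\setminus V$ to the inclusion $Z\subset T_v$. Therefore $\mu\circ j$ is homotopic to the homotopy equivalence $Z\subset T$, and $j$ has a left homotopy inverse. By the homotopy extension property, $j(Z)$ is a retract of $M$. $\Box$

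**4.4. Proof of Theorem A′.** Now $K$ and $\partial K$ are embedded, and we take $L\ge\max\{L_K,L_{\partial K}\}$. Let $R_v$ be the component of $R$ containing $v$. By Theorem 3.1(ii), we may regard its universal cover $\tilde R$ as a closed subset of $H$, with a lift of $v$ placed at $o$ as in (5).

Let $\Sigma'\subset\tilde R$ be the component of the preimage of $M$ which contains the corresponding lift of $j(Z)$. Let $\Gamma$ be its stabilizer in $\pi_1(R_v)$. This is the image of $\pi_1(M)$ in $\pi_1(X)$, so it is torsion-free.

We first identify $\Gamma$. Collapsing each $T_w$, $w\in V$, to a point gives a map $M_0\to\partial R$ which is homotopic in $R$ to the inclusion. Composing it with the equivalence of Proposition 4.3(b), we obtain a map from $M$ to a component $P$ of $\partial R$. This map is $\pi_1$-surjective because $T$ is connected. It is a homotopy equivalence if $T$ is contractible.

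By Theorem 3.1(ii) for $\partial K$, the group $\Gamma\cong\pi_1(P)$ is convex cocompact. If $Z$ is contractible, then $\pi_1(M)\to\Gamma$ is an isomorphism. In that case $\Sigma'$ is the universal cover of $M$, and it is contractible.

Now $\Sigma'$ is a connected, properly embedded hypersurface, so it divides $H$ into two domains. Let $\mathcal C$ be the closure of the one for which $\nabla F$ points outward. It is closed, connected and locally convex, and hence convex.

Outer normal rays from distinct boundary points of a convex set are not asymptotic, since the nearest point projection does not increase distances. Thus $\nu$ is an equivariant diffeomorphism from $\Sigma'$ onto a domain $\Omega\subset S^n$, and $M=\Omega/\Gamma$. The action on $\Omega$ is proper, so $\Omega\subset\Omega(\Gamma)$. Since $\Omega/\Gamma$ is open and compact in $\Omega(\Gamma)/\Gamma$, the domain $\Omega$ is a component of $\Omega(\Gamma)$.

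By (6), we have $Z\subset\Omega$, and the projection $Z\to M$ is $j$. It remains only to prove that $\Omega\subset U$.

The radial segment from $o$ to $j_1(\theta)$ meets $\Sigma'$ only at its end, where it points outward. So $o\in\mathcal C$. Let $\zeta\in\Omega$. The ray from $o$ to $\zeta$ is asymptotic to an outer normal ray. It therefore leaves $\mathcal C$, at some point $y\in\Sigma'\subset\tilde R$.

If $y$ lies in the conical $L$-ball about $o$, then $\zeta\in T$. Otherwise, a shortest path in $\tilde R$ from $o$ to $y$ passes through $\exp_o(L\theta)$ for some $\theta\in T$. By Theorem 3.1(ii), this point is within distance $c$ of $[o,y]$, where $c$ does not depend on $L$. Hence the angle between $\theta$ and $\zeta$ is at most
$$\arcsin\frac{\sinh c}{\sinh L}.$$
Since $T$ is a compact subset of the open set $Z^+\subset U$, we obtain $\Omega\subset U$ for large $L$. $\Box$
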